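\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Exc}{Exc}
\newcommand{\IC}{\mathit{IC}}
\newcommand{\IH}{\mathit{IH}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}

\begin{document}
\keywords{Kodaira problem, K\"ahler groups, Betti numbers, multiple fibers}
\subjclass[2020]{32J27, 32Q55, 14F35, 14F45}
\title[The Kodaira problem and Betti numbers]{The Kodaira problem for fundamental groups and Betti numbers}
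\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
In every dimension $n\ge10$ we construct a compact K\"ahler manifold $X$ such that no projective manifold has both the fundamental group and the Betti numbers of $X$. Each of the two invariants separately is realized by a projective $n$-fold. The manifold $X$ is a single blow-up of a torus fibration with many multiple fibers. The conclusion persists if the fundamental group is replaced by its pro-$2$ completion.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Kodaira's problem asks how far a compact K\"ahler manifold can be from a projective one. The question can be put for any collection of invariants:
\begin{defn}
Let $X$ be a compact K\"ahler manifold. A collection of invariants of $X$ is called \emph{projectively realizable} if there is one projective manifold on which all of them take the same values as on $X$.
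\end{defn}

If $X$ has arbitrarily small projective deformations, its diffeomorphism type is projectively realizable. Such deformations exist for surfaces by Kodaira~\cite{Kod63}. For threefolds, Schrack~\cite{Schrack12} treated several uniruled cases and Lin~\cite{Lin} settled the problem in general. Hacon and Wang~\cite{HW26} have recently constructed them for minimal models of any dimension.

Voisin~\cite{Voi04,Voi06} showed that from dimension four on, the homotopy type need not be projectively realizable. Her obstruction lies in the cup product, which forces every compatible Hodge structure to have an endomorphism incompatible with a polarization. Wang~\cite{Wan16} found a similar obstruction in the cohomology jump loci. The coarser classical invariants have so far behaved differently. Jiang and Li~\cite{JL26} proved that the fundamental group is always projectively realizable, and the Hodge numbers of projective manifolds satisfy no linear relations~\cite{KS13}, polynomial relations or congruences~\cite{PS19} beyond those valid for all compact K\"ahler manifolds.

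We show that these coarse invariants, taken together, do separate the two classes:
\begin{thm}\label{thm:main}
For every $n\ge10$ there is a compact K\"ahler manifold $X$ of dimension $n$ such that no projective manifold has the same fundamental group and the same Betti numbers as $X$.
\end{thm}
In particular, the homotopy and homology groups of $X$, regarded as abstract groups, are not projectively realizable. We construct $X$ in section~\ref{sec:constr}, where we also check that neither invariant alone is responsible:
\begin{thm}\label{thm:sep}
For the manifold $X$ of Theorem~\ref{thm:main}, there exist
\begin{enumerate}[(i)]
\item a projective $n$-fold with the fundamental group of $X$, and
\item a projective $n$-fold with the Hodge numbers, hence the Betti numbers, of $X$.
\end{enumerate}
\end{thm}

The manifold $X$ is the blow-up of a torus fibration $Y$ along a threefold which is swept out by a subtorus of the fiber. This subtorus is built from the graph of an endomorphism that cannot exist on an abelian surface; the use of such graphs is Voisin's idea. Our task is to recover the endomorphism without knowing the cohomology ring. For this purpose we give $Y$ a very large number of double fibers. They let $\pi_1(Y)$ record the reduction of the endomorphism modulo $2$. They do not affect the Betti numbers of $Y$. On the other hand, we prove in section~\ref{sec:euler} that they make the cohomology of a horizontal subvariety very large, unless that subvariety is invariant under a subtorus containing prescribed $2$-torsion points.

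In section~\ref{sec:small} we use this estimate to study projective manifolds that map to a projective version of $Y$ and have only slightly larger Betti numbers. In section~\ref{sec:group} we obtain such a map from the fundamental group. The outcome is the following sharper form of Theorem~\ref{thm:main}:
\begin{thm}\label{thm:sharp}
Let $X$ be as above and let $V$ be a projective manifold of dimension $n$. Suppose that $\pi_1(V)$ and $\pi_1(X)$ have isomorphic pro-$2$ completions and that $b_j(V)\le b_j(X)$ for all $j$. Then
\[b_4(V)\le b_4(X)-6.\]
\end{thm}

We do not decide whether the Betti numbers or the Hodge numbers alone are always projectively realizable, nor whether Theorem~\ref{thm:main} holds for $4\le n\le9$.

\section{Torus fibrations with multiple fibers}\label{sec:constr}
In this section we define the fibrations $Y$, examine certain subtori of their fibers, and construct $X$. Manifolds are connected. Cohomology has complex coefficients unless stated otherwise, and $b(\cdot)$ denotes the sum of all Betti numbers.

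\subsection{The fibrations}
Let $L=\{x\in\ZZ^4\mid\sum x_i\text{ is even}\}$. Let $G$ be the group of order $32$ generated by the sign changes of an even number of coordinates and by the cyclic permutation of the coordinates. It contains $-1$. The sign changes act on the four coordinates by four distinct characters, which $G$ permutes transitively, so $L\otimes\CC$ is irreducible. The vectors
\[v_1=(2,0,0,0),\qquad v_2=(1,1,1,1)\]
are fixed by $G$ modulo $2L$. The linear forms $\lambda_1=\frac12(x_1+x_2-x_3-x_4)$ and $\lambda_2=x_2$ are integral on $L$ and satisfy $\lambda_i(v_j)=\delta_{ij}$.

Let $A_0$ be a two-dimensional complex torus and $\tau$ an endomorphism of the group $A_0[2]\cong\mathbb{F}_2^4$. Then $A:=L\otimes_\ZZ A_0$ is an eight-dimensional torus with an action of $G$ and homomorphisms $\lambda_1,\lambda_2\colon A\to A_0$. The subgroup
\[S:=\{\,v_1\otimes u+v_2\otimes\tau(u)\mid u\in A_0[2]\,\}\subset A[2]\]
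has order $16$ and is fixed pointwise by $G$. Hence $H:=S\times\{\pm1\}$ acts on $A$ by $x\mapsto\pm x+s$, and this action commutes with that of $G$.

Fix a basis $s_1,\dots,s_4$ of $S$ and put $k:=2^{19}$. Let $E$ be an elliptic curve and $D\to E$ a connected Galois cover with group $H$ and $4k$ branch points, such that each $s_j$ is the local monodromy at exactly $k$ of them. Such a cover exists because $k$ is even: one sends the two standard generators of the handle to $-1$ and $1$. The only non-trivial elements of $H$ with fixed points on $D$ are the $s_j$, and these act on $A$ as non-zero translations. Therefore
\[Y_0:=(A\times D)/H\]
is a compact K\"ahler manifold of dimension $9$. The reduced fibers of $Y_0\to E$ are the tori $A$ and $A/\langle s_j\rangle$. Since $D/S\to E$ is an \'etale double cover, the K\"unneth formula gives
\begin{equation}\label{eq:cohY0}
H^*(Y_0)=H^{\mathrm{even}}(A)\otimes H^*(E).
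\end{equation}
Thus $b(Y_0)=2^{17}$ and the Euler number $e(Y_0)$ vanishes.

Now let $m:=n-9\ge1$. Choose curves $C_1,\dots,C_m$ and a connected \'etale $G$-cover $\tilde C_1\to C_1$, and put
\[Y_1:=(Y_0\times\tilde C_1)/G,\qquad Y_i:=Y_{i-1}\times C_i\quad(2\le i\le m),\qquad Y:=Y_m.\]
By~\eqref{eq:cohY0} and the Chevalley--Weil formula, the Hodge numbers of $Y_i$ depend only on the genera $g_1,\dots,g_i$ of $C_1,\dots,C_i$. We fix these genera once and for all, one after the other, so that
\begin{equation}\label{eq:genera}
g_i>b(Y_{i-1})+9.
\end{equation}
Note that $H^1(Y_i)=H^1(E\times C_1\times\dots\times C_i)$. We will use the notation
\begin{gather*}
B:=C_1\times\dots\times C_m,\qquad \tilde B:=\tilde C_1\times C_2\times\dots\times C_m,\\
\tilde Y:=A\times D\times\tilde B,\qquad Q:=H\times G.
\end{gather*}
The $2$-group $Q$ acts freely on $\tilde Y$ with quotient $Y$, and $Y\to B$ is a fiber bundle with fiber $Y_0$. The $n$-fold $Y$ is projective if and only if $A_0$ is an abelian surface.

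\begin{defn}
A manifold $Y$ obtained in this way is called \emph{admissible} if $\tau$ has characteristic polynomial $x(x^3+x+1)$.
\end{defn}

\subsection{Subtori containing $S$}
\begin{lem}\label{lem:inv}
A $G$-invariant subtorus $K\subset A$ has dimension $0$, $4$ or $8$. If it contains $S$, then $K=A$.
\end{lem}
\begin{proof}
By Schur's lemma, $K=L\otimes K_0$ for a subtorus $K_0\subset A_0$. If $S\subset K$, then $K_0\supset\lambda_1(S)=A_0[2]$, so $K_0=A_0$.
\end{proof}
The next lemma is the source of the difference between the projective and the K\"ahler case.
\begin{lem}\label{lem:arith}
If $Y$ is admissible and projective, then every subtorus $K\subset A$ containing $S$ has dimension at least $3$.
\end{lem}
\begin{proof}
Otherwise $\dim K=2$ and $K[2]=S$. As $\lambda_1$ is injective on $S$, the map $\lambda_1\colon K\to A_0$ is an isogeny of odd degree $d$. Let $\rho\colon A_0\to K$ be the isogeny with $\lambda_1\circ\rho=d$. For $u\in A_0[2]$ we have $\rho(u)=v_1\otimes u+v_2\otimes\tau(u)$. Hence $\psi:=\lambda_2\circ\rho\in\End(A_0)$ induces $\tau$ on $A_0[2]$.

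The characteristic polynomial of $\psi$ on $H_1(A_0,\ZZ)$ is therefore congruent to $x(x^3+x+1)$ modulo $2$, and in particular it is separable. Since it is the product of a complex quadratic polynomial and its conjugate, it has no real root. It is not a product of two rational quadratic polynomials either, because $x^3+x+1$ is irreducible modulo $2$. So $\QQ(\psi)$ is a quartic field with a prime of residue degree $3$ over $2$. Such a field has no quadratic subfield.

But every quartic subfield of $\End(A_0)\otimes\QQ$ has a quadratic subfield. Indeed, if $A_0$ is simple, it is a CM field. If $A_0$ is not simple, a quartic subfield exists only when $\End(A_0)\otimes\QQ$ is the algebra of $2\times2$ matrices over an imaginary quadratic field, and then it contains the center.
\end{proof}

\subsection{The manifold $X$}
The polynomial $x^4+x^2+x+2$ has no real root and reduces to $x(x^3+x+1)$ modulo $2$. For $U:=\ZZ[x]/(x^4+x^2+x+2)$ we thus have an isomorphism of real algebras $U\otimes\RR\cong\CC^2$. Let $A_0:=\CC^2/U$, let $\varphi\in\End(A_0)$ be multiplication by $x$, and let $\tau:=\varphi|_{A_0[2]}$. The resulting manifold $Y$ is admissible. The homomorphism
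\[\iota\colon A_0\to A,\qquad u\mapsto v_1\otimes u+v_2\otimes\varphi(u),\]
is an embedding, since $\lambda_1\circ\iota$ is the identity. Its image contains $S$, so it is invariant under $H$. We obtain a smooth threefold
\[Z:=(\iota(A_0)\times D)/H\subset Y_0.\]
We place $Z$ in one fiber of $Y\to B$ and define $X$ to be the blow-up of $Y$ along $Z$. It is a compact K\"ahler manifold with $\pi_1(X)=\pi_1(Y)$.

As in~\eqref{eq:cohY0} we have $H^*(Z)=H^{\mathrm{even}}(A_0)\otimes H^*(E)$, so the Betti numbers of $Z$ are $1,2,7,12,7,2,1$. The blow-up formula gives
\begin{equation}\label{eq:excess}
b_j(X)-b_j(Y)=\sum_{i=1}^{n-4}b_{j-2i}(Z).
\end{equation}
This number is at most $16$ for every $j$, and it equals $1$, $2$, $8$ for $j=2$, $3$, $4$.

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
For (i), change the complex structure of $A_0$ into that of an abelian surface and keep $\tau$. This produces a projective manifold diffeomorphic to $Y$. For (ii), repeat the construction of $X$ with an abelian surface $A_0$ and $\varphi=0$. The Hodge numbers of $Y$ and $Z$ do not change, so neither do those of the blow-up.
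\end{proof}

\section{Subvarieties: Euler characteristics and stabilizers}\label{sec:euler}
Throughout this section $A_0$ is an abelian surface. We want to show that subvarieties of $Y_0$ with small intersection cohomology are very special.

We write $\IC_W$ for the intersection complex of a projective variety $W$, normalized to be perverse, and $\IH^j(W)=H^{j-\dim W}(W,\IC_W)$. We use the decomposition theorem~\cite{BBD82} and two of its standard consequences for irreducible projective varieties. First, if $W'\to W$ is surjective, then $\IH^j(W)$ is a direct summand of $\IH^j(W')$. Second, $\IH^1(W)$ is the first cohomology of a resolution of $W$. We also need the following facts about a perverse sheaf $P$ on an abelian variety.
\begin{enumerate}[(P1)]
\item For a general local system $\alpha$ of rank one, $H^i(P\otimes\alpha)=0$ for $i\ne0$ \cite{KW15,Schnell15}. By semicontinuity, $0\le\chi(P)\le\dim H^0(P)$. (The first inequality is due to Franecki and Kapranov~\cite{FK00}.)
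\item If $P$ is simple and $\chi(P)=0$, then its support is invariant under translation by a non-zero abelian subvariety~\cite{Schnell15}.
\end{enumerate}

\begin{lem}\label{lem:chi}
Let $A'$ be an abelian variety, $C$ a smooth projective curve of genus $g$ and $P$ a perverse sheaf on $A'\times C$. For general $c\in C$, the perverse sheaf $P_c:=P|_{A'\times\{c\}}[-1]$ satisfies
\[\chi(P)\ge(2g-2)\,\chi(P_c).\]
\end{lem}
\begin{proof}
The constructible function $c\mapsto\chi(A'\times\{c\},P)$ has general value $-\chi(P_c)$. At a special point it exceeds this value by the Euler characteristic of the perverse sheaf of vanishing cycles, which is non-negative by (P1). Integrating over $C$ with respect to the Euler characteristic gives the claim.
\end{proof}

For a subvariety $W$ of $A$ or of a product $A\times M$, let $K(W)$ be the largest abelian subvariety of $A$ whose translations preserve $W$.
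\begin{lem}\label{lem:stab}
Let $W\subset A\times M$ be an irreducible subvariety dominating the irreducible variety $M$. Then $K(W')=K(W)$ for every component $W'$ of a very general fiber of $W\to M$.
\end{lem}
\begin{proof}
Clearly $K(W)\subset K(W')$. If $K\not\subset K(W)$ is an abelian subvariety, then $\{w\in W\mid w+K\subset W\}$ is a proper closed subset of $W$, so it contains no component of a general fiber. There are only countably many such $K$.
\end{proof}

If $W\subset Y_0$ is irreducible, the components of its preimage in $A\times D$ are permuted transitively by $H$. Since $H$ acts on $A$ by maps $x\mapsto\pm x+s$, they all have the same group $K(\cdot)$, which we denote by $K(W)$. We can now make use of the double fibers:
\begin{prop}\label{prop:large}
Let $W\subset Y_0$ be an irreducible subvariety dominating $E$. If $\dim\IH^*(W)\le2^{17}$, then $S\subset K(W)$.
\end{prop}
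\begin{proof}
Put $K:=K(W)$ and suppose that $S\not\subset K$. Let
\[\bar A:=A/K,\qquad\bar D:=D/(S\cap K),\qquad\bar H:=H/(S\cap K).\]
The Galois cover $\bar D\to E$ has ramification index $2$ at the points with local monodromy $s_j\notin K$, and it is \'etale elsewhere. There are at least $k$ such points, so
\[2g(\bar D)-2\ge\lvert\bar H\rvert\cdot k/2.\]
Moreover $\bar H$ acts freely on $\bar A\times\bar D$, because each $s_j\notin K$ is a non-zero translation of $\bar A$.

Let $\bar W$ be the image of $W$ in $(\bar A\times\bar D)/\bar H$, and let $W'\subset\bar A\times\bar D$ be the preimage of $\bar W$. The restriction of $\IC_{W'}[-1]$ to a very general fiber over $\bar D$ is the direct sum of the intersection complexes of the components of that fiber. By Lemma~\ref{lem:stab}, none of these components is invariant under a non-zero abelian subvariety of $\bar A$. So the restriction has Euler characteristic at least $1$ by (P1) and (P2). Lemma~\ref{lem:chi} gives
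\[\lvert\bar H\rvert\cdot\chi(\IC_{\bar W})=\chi(\IC_{W'})\ge\lvert\bar H\rvert\cdot k/2.\]
Hence $\dim\IH^*(W)\ge\dim\IH^*(\bar W)\ge k/2=2^{18}$, a contradiction.
\end{proof}

\section{Projective manifolds with small Betti numbers}\label{sec:small}
This section is devoted to the following statement.
\begin{prop}\label{prop:small}
Let $Y$ be admissible and projective, $V$ a projective manifold of dimension $n$, and $f\colon V\to Y$ a morphism. Put $\delta_j:=b_j(V)-b_j(Y)$ and assume that
\begin{enumerate}[(i)]
\item $\tilde V:=V\times_Y\tilde Y$ is connected,
\item $f^*\colon H^1(Y)\to H^1(V)$ is injective, and
\item $\delta_j\le16$ for all $j$, with $\delta_2\le1$, $\delta_3\le2$ and $\delta_4\le8$.
\end{enumerate}
Then $\delta_4\le2$.
\end{prop}
We keep these assumptions until the end of the section. We first show that $f$ is generically finite. It need not be birational, so we then analyze the finite part of its Stein factorization before turning to the exceptional locus.

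\subsection{Surjectivity}
\begin{lem}\label{lem:fibers}
The map $V\to B$ is surjective. Its general fiber $V_b$ is connected, dominates $E$, and satisfies $b_j(V_b)\le b_j(Y_0)$ for all $j$.
\end{lem}
\begin{proof}
Starting from $V_m:=V$, we pass to general fibers over $C_m,\dots,C_1$ in turn. Let $i\ge1$, and let $V_i\to Y_i$ be a morphism from a projective manifold which is injective on $H^1$ and satisfies $b_j(V_i)\le b_j(Y_i)+16$ for all $j$.

The map $\pi\colon V_i\to C_i$ is non-constant. Its fibers are connected, since otherwise the Riemann--Hurwitz formula would give $b_1(V_i)\ge4g_i-2$, whereas
\[b_1(V_i)\le2g_i+b(Y_{i-1})+16<4g_i-2\]
by~\eqref{eq:genera}. Let $V_{i-1}$ be a general fiber. It maps to the corresponding fiber $Y_{i-1}$ of $Y_i\to C_i$. The kernel of $H^1(V_i)\to H^1(V_{i-1})$ is $H^1(C_i)$, so $H^1(Y_{i-1})=H^1(Y_i)/H^1(C_i)$ injects into $H^1(V_{i-1})$.

A constructible sheaf of generic rank $r$ on $C_i$ has $\dim H^1\ge(2g_i-2)r$. To see this, divide by the sections with finite support and compute the Euler characteristic. The Leray spectral sequences of $V_i$ and $Y_i$ over $C_i$ therefore give
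\[\begin{split}
(2g_i-2)\,b_j(V_{i-1})&\le\dim H^1(C_i,R^j\pi_*\CC)\le b_{j+1}(V_i)\le b_{j+1}(Y_i)+16\\
&\le2g_i\,b_j(Y_{i-1})+b_{j+1}(Y_{i-1})+b_{j-1}(Y_{i-1})+16\\
&\le(2g_i-2)\,b_j(Y_{i-1})+2b(Y_{i-1})+16.
\end{split}\]
By~\eqref{eq:genera}, this implies $b_j(V_{i-1})\le b_j(Y_{i-1})$ for all $j$.

After $m$ steps we have the asserted properties for a Zariski dense set of points $b\in B$; the fiber dominates $E$ because $H^1(E)$ injects into its cohomology. These properties are constant on the open subset of $B$ over which $V\to B$ is smooth.
\end{proof}

\begin{lem}\label{lem:surj}
The map $f$ is surjective. For general $b\in B$, the map $V_b\to Y_0$ is finite and $e(V_b)=0$.
\end{lem}
\begin{proof}
The image $\tilde W\subset\tilde Y$ of $\tilde V$ is irreducible and $Q$-invariant, so $K(\tilde W)$ is $G$-invariant. Choose a very general point of $\tilde B$ with image $b\in B$, and use it to identify the fiber of $Y$ over $b$ with $Y_0$. By Lemma~\ref{lem:stab}, the subvariety $W:=f(V_b)\subset Y_0$ has $K(W)=K(\tilde W)$. By Lemma~\ref{lem:fibers}, it is irreducible, dominates $E$ and satisfies $\dim\IH^*(W)\le b(V_b)\le2^{17}$. Proposition~\ref{prop:large} gives $S\subset K(W)$, so $K(W)=A$ by Lemma~\ref{lem:inv}. Thus $W=Y_0$, and $f$ is surjective.

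For general $b$, the pull-back $H^*(Y_0)\to H^*(V_b)$ is now injective, hence bijective by Lemma~\ref{lem:fibers}. Consequently $e(V_b)=e(Y_0)=0$. Since an ample class on $V_b$ is a pull-back from $Y_0$, no curve in $V_b$ is contracted.
\end{proof}

\subsection{The Stein factorization}
Write the Stein factorization of $f$ as
\[V\stackrel{\mu}{\longrightarrow}Y'\stackrel{q}{\longrightarrow}Y.\]
Here $Y'$ is normal, $q$ is finite and $\mu$ is birational. Let $\Delta\subset\tilde Y$ be the branch divisor of $\tilde Y':=Y'\times_Y\tilde Y\to\tilde Y$. We set $K:=K(\Delta)$, with $K=A$ if $\Delta$ is empty.

The use of holomorphic $1$-forms in the next proof is taken from Sawin's appendix to~\cite{DJL17}.
\begin{lem}\label{lem:branch}
The abelian subvariety $K$ is $G$-invariant of dimension at least $4$. The singular locus of $Y'$ is empty or has dimension at least $4$.
\end{lem}
\begin{proof}
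The fiber of $\tilde V$ over a general point of $\tilde B$ is an \'etale cover of $V_b$. By Lemma~\ref{lem:surj} it has Euler number $0$ and is finite over $A\times D$. Apply Lemma~\ref{lem:chi} and (P1) to the direct image of its constant perverse sheaf. Since $g(D)\ge2$, we find that every component $F$ of a general fiber of $\tilde V\to D\times\tilde B$ has $e(F)=0$.

Such an $F$ is a smooth eightfold with a finite map $a\colon F\to A$. By generic smoothness, the locus where $da$ has corank at least $i$ has dimension at most $8-i$. Hence
\[\{(x,\omega)\in F\times H^0(\Omega^1_A)\mid(a^*\omega)(x)=0\}\]
has dimension at most $8$, and a general form $a^*\omega$ has finitely many zeros. Counted with multiplicities, their number is $e(F)=0$. By the theorem of Popa and Schnell~\cite{PS14}, a projective manifold with a nowhere vanishing holomorphic $1$-form is not of general type.

Kawamata's theorem on finite covers of abelian varieties \cite[Theorem~13]{Kaw81} says that some finite \'etale cover of $F$ is the product of an abelian variety of dimension $8-\kappa(F)>0$ and a variety of general type. By the rigidity lemma, the map from this product to $A$ is equivariant for translations in the first factor. So the branch divisor of $a$ is invariant under a non-zero abelian subvariety of $A$.

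The manifolds $F$ are the general fibers of the Stein factorization $\tilde V\to\Sigma$ of $\tilde V\to D\times\tilde B$, and $\Sigma$ is irreducible. By countability, one abelian subvariety $K_1\ne0$ works for a Zariski dense set of points of $\Sigma$. Let $\Delta_1$ be a component of $\Delta$. If it does not dominate $D\times\tilde B$, it is invariant under $A$. If it does, it is the image of a component of the ramification divisor of $\tilde V\to\tilde Y$ which dominates $\Sigma$. That component meets a general $F$ in a union of components of the ramification divisor of $a$. Thus $\Delta_1$ has a Zariski dense $K_1$-invariant subset and is itself $K_1$-invariant.

We conclude that $K\supset K_1$ is non-zero. It is $G$-invariant because $\Delta$ is, so $\dim K\ge4$ by Lemma~\ref{lem:inv}.

By purity, $\tilde Y'\to\tilde Y$ is \'etale over $\tilde Y\setminus\Delta$. As $K$ is connected, its translations lift to this \'etale cover, and therefore to the normalization $\tilde Y'$. So the image in $\tilde Y$ of the singular locus of $\tilde Y'$ is $K$-invariant, which proves the second assertion.
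\end{proof}

We next show that $q$ contributes no cohomology. The reason is that any contribution would be multiplied by the cohomology of $K$ and would then be too large.
\begin{lem}\label{lem:IH}
We have $\dim\IH^j(Y')=b_j(Y)$ for all $j$.
\end{lem}
\begin{proof}
Write $q_*\IC_{Y'}=\CC_Y[n]\oplus R$. Since $\IH^*(Y')$ is a summand of $H^*(V)$, assumption~(iii) gives
\begin{equation}\label{eq:16}
\dim H^i(Y,R)\le16\quad\text{for all }i.
\end{equation}
We must show that $H^*(Y,R)=0$.

The pull-back $\tilde R$ of $R$ to $\tilde Y$ is the intermediate extension of a local system with finite monodromy on $\tilde Y\setminus\Delta$. The group $K$ acts on $\tilde Y\setminus\Delta$, so the image of $\pi_1(K)$ in $\pi_1(\tilde Y\setminus\Delta)$ is central. We decompose the local system according to the characters of $\pi_1(K)$. Each such character extends to a character $\alpha$ of $\pi_1(A)$. Let
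\[p\colon\tilde Y\to\bar Y:=(A/K)\times D\times\tilde B\]
be the projection. The corresponding summand of $\tilde R$ is then of the form $\alpha\otimes p^*\bar R_\alpha[\dim K]$, with $\bar R_\alpha$ perverse. If $\alpha$ is non-trivial on $\pi_1(K)$, then $Rp_*\alpha=0$ and the summand has no cohomology.

There remains the summand $p^*\bar R[\dim K]$ belonging to the trivial character. Here $\bar R$ is $Q$-equivariant and is again the intermediate extension of a local system with finite monodromy. The surjection $H^*(A)\to H^*(K)$ splits $Q$-equivariantly. By Leray--Hirsch we get, up to a shift in each summand,
\[H^*(Y,R)=\bigoplus_j\bigl(H^j(K)\otimes H^*(\bar Y,\bar R)\bigr)^Q.\]
On $H^j(K)$, the group $S$ acts trivially and $-1\in H$ acts by $(-1)^j$.

The direct image of $\bar R$ on $\tilde B$ is a $G$-equivariant complex with a commuting action of $H$. Its summand on which $S$ acts trivially and $-1$ acts by $\varepsilon\in\{\pm1\}$ descends to a complex $M_\varepsilon$ on $B$. By the decomposition theorem, $M_\varepsilon$ is a direct sum of shifted simple perverse sheaves. If $\mathcal{H}^j$ denotes the local system on $B$ defined by the $G$-module $H^j(K)$, the formula above becomes
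\[H^*(Y,R)=\bigoplus_jH^*\bigl(B,\mathcal{H}^j\otimes M_{(-1)^j}\bigr).\]

Suppose that a shift of a simple perverse sheaf $P$ occurs in $M_\varepsilon$. The product $B$ of curves of genus at least $2$ embeds in its Albanese variety and contains no abelian variety of positive dimension. So $\chi(P)\ge1$ by (P1) and (P2). Take $j\in\{3,4\}$ with $(-1)^j=\varepsilon$. Since $\dim K\ge4$, property (P1) gives
\[\dim H^0(B,\mathcal{H}^j\otimes P)\ge\chi(\mathcal{H}^j\otimes P)=b_j(K)\,\chi(P)\ge\binom83=56.\]
This contradicts~\eqref{eq:16}. Hence $M_1=M_{-1}=0$.
\end{proof}

\subsection{The exceptional divisor}
\begin{proof}[Proof of Proposition~\ref{prop:small}]
If $\mu$ is an isomorphism, then $\delta_4=0$ by Lemma~\ref{lem:IH}. So assume that $\mu$ contracts a curve. Then an ample class on $V$ does not come from $Y$, whence $\delta_2=1$.

By the decomposition theorem, $R\mu_*\CC_V[n]$ is the direct sum of $\IC_{Y'}$ and of shifted simple perverse sheaves supported in the image of the exceptional locus $\Exc(\mu)$. By Lemma~\ref{lem:IH}, the latter summands contribute a subspace of dimension $\delta_j$ to $H^j(V)$. In particular, some non-zero class in $H^2(V)$ vanishes on $V\setminus\Exc(\mu)$. Hence $\Exc(\mu)$ contains a prime divisor $\Xi$.

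By the negativity lemma \cite[Lemma~3.39]{KM98}, $\Xi$ is negative on some contracted curve. Therefore
\[H^2(V,\QQ)=f^*H^2(Y,\QQ)\oplus\QQ[\Xi].\]
Writing an ample class in this decomposition, we see that $\Xi$ is negative on every contracted curve. So $\Exc(\mu)=\Xi$, and all contracted curves are numerically proportional.

Put $Z':=\mu(\Xi)$ and let $c\ge2$ be its codimension. Over a dense open subset of $Z'$, the fibers of $\mu$ have dimension $c-1$, and $R^{2c-2}\mu_*\CC$ is the permutation local system on their components of that dimension. It has the constant sheaf as a summand. At a general point of $Z'$, the complex $\IC_{Y'}[-n]$ has cohomology only in degrees less than $c$, and $c\le2c-2$. It follows that $\IC_{Z'}[2-c]$ is a summand of $R\mu_*\CC_V[n]$. By Verdier duality, so is $\IC_{Z'}[c-2]$. For $W:=q(Z')$ we obtain
\begin{equation}\label{eq:center}
\dim\IH^j(W)\le\dim\IH^j(Z')\le\delta_{j+2}\quad\text{for all }j.
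\end{equation}

We claim that $\dim W\le1$. Since $\dim\IH^1(W)\le2$, the variety $W$ dominates none of the curves $C_i$. It is thus contained in a fiber of $Y\to B$, which we identify with $Y_0$.

Suppose that $W$ dominates $E$. By~\eqref{eq:center} we have $\dim\IH^*(W)\le19\cdot16$, so $S\subset K(W)$ by Proposition~\ref{prop:large}. Lemma~\ref{lem:arith} now gives $\dim K(W)\ge3$. A general $K(W)$-orbit in the preimage of $W$ in $A\times D$ maps into the smooth locus $W_{\mathrm{reg}}$. In view of~\eqref{eq:cohY0}, the surjection $H^2(A)\to H^2(K(W))$ therefore factors as
\[H^2(A)\subset H^2(Y_0)\to\IH^2(W)\to H^2(W_{\mathrm{reg}})\to H^2(K(W)).\]
So $\dim\IH^2(W)\ge\binom62=15$, which contradicts~\eqref{eq:center} and $\delta_4\le8$.

Hence $W$ lies in a reduced fiber of $Y_0\to E$, which is an abelian variety. Then $2\dim W\le\dim\IH^1(W)\le2$, proving the claim.

The singular locus of $Y'$ is contained in $Z'$ and thus has dimension at most $1$. By Lemma~\ref{lem:branch}, $Y'$ is smooth. The canonical divisors satisfy $K_V=\mu^*K_{Y'}+r\,\Xi$ with $r\ge c-1$. So $\mu$ is the contraction of an extremal ray of length $l\ge c-1$. Since $Z'$ is a point or a curve and $\Xi$ is irreducible, all non-trivial fibers of $\mu$ have dimension $c-1$. For a divisorial extremal contraction, every non-trivial fiber has dimension at least $l$ \cite[Theorem~1.1]{Wis91}, so $l=c-1$.

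By \cite[Theorem~5.1]{AO02}, a divisorial extremal contraction of a projective manifold whose non-trivial fibers all have dimension equal to its length is the blow-up of a smooth subvariety. Thus $\mu$ is the blow-up of a point or of a smooth curve. Together with Lemma~\ref{lem:IH}, this gives $\delta_4=b_4(V)-b_4(Y')\le2$.
\end{proof}

\section{The fundamental group}\label{sec:group}
It remains to produce the morphism $f$. We use Catanese's isotropic subspace theorem \cite{Cat91} (see also \cite[Chapter~2]{ABCKT96}). For a compact K\"ahler manifold $M$, it states that every subspace of $H^1(M)$ of dimension at least $2$ on which the cup product vanishes is pulled back by a fibration $M\to C$, with connected fibers, onto a curve of genus at least $2$. The subspaces $H^1(C)$ belonging to different fibrations are defined over $\QQ$ and intersect trivially. They are therefore exactly the maximal linear subspaces in the union of all isotropic planes. In particular, the kernel of $\bigwedge^2H^1(M)\to H^2(M)$ determines them.

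\begin{prop}\label{prop:group}
Let $Y$ be admissible, and let $V$ be a projective manifold such that $\pi_1(V)$ and $\pi_1(Y)$ have isomorphic pro-$2$ completions. Then there are an admissible projective manifold $Y^*$ and a morphism $f\colon V\to Y^*$ satisfying conditions (i) and (ii) of Proposition~\ref{prop:small}.
\end{prop}
\begin{proof}
As $Q$ is a $2$-group, the given isomorphism defines a connected \'etale $Q$-cover $\tilde V\to V$ and identifies the pro-$2$ completions of $\pi_1(\tilde V)$ and $\pi_1(\tilde Y)$. We obtain a $Q$-equivariant isomorphism
\begin{equation}\label{eq:H1}
H_1(\tilde V,\ZZ)\otimes\ZZ_2\cong H_1(\tilde Y,\ZZ)\otimes\ZZ_2.
\end{equation}
It identifies the classes of the extensions of $Q$ by these modules that are defined by the two fundamental groups.

We first construct the curves. The kernel of the rational cup product on $\bigwedge^2H^1$ is dual to $(\gamma_2/\gamma_3)\otimes\QQ$, where $\gamma_\bullet$ is the lower central series of the fundamental group \cite[Chapter~3]{ABCKT96}. After tensoring with $\QQ_2$, this kernel depends only on the pro-$2$ completion. Choosing an embedding $\QQ_2\subset\CC$, we thus get a $Q$-equivariant isomorphism $H^1(\tilde V)\cong H^1(\tilde Y)$ which respects the kernels of the cup products.

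By the discussion above, the projections of $\tilde Y$ onto $D,\tilde C_1,C_2,\dots,C_m$ correspond to fibrations of $\tilde V$ onto curves $D^*,\tilde C_1^*,C_2^*,\dots,C_m^*$. The first cohomology of each new curve is a $Q$-stable subspace of $H^1(\tilde V)$, isomorphic as a $Q$-module to that of the old curve. Hence $Q$ acts on the new curves, and the fibrations are equivariant.

An automorphism of a curve of genus at least $2$ is the identity if it acts trivially on $H^1$. Otherwise its number of fixed points is $2$ minus its trace on $H^1$. So $Q$ acts on each new curve with the same kernel and the same numbers of fixed points as on the old one, and the quotient curves have the same genera. The new curves therefore satisfy all requirements of section~\ref{sec:constr}.

We now construct the torus. Let $U:=H_1(A_0,\ZZ)$. Let $\Lambda$ be the largest torsion-free quotient of $H_1(\tilde V,\ZZ)$ on which both $-1\in H$ and $-1\in G$ act as $-1$. It is the lattice of a quotient of $\Alb(\tilde V)$. Since $G$ acts trivially on $D$ and $H$ acts trivially on $\tilde B$, the corresponding quotient for $\tilde Y$ is $L\otimes U$. So~\eqref{eq:H1} gives
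\[\Lambda\otimes\ZZ_2\cong L\otimes U\otimes\ZZ_2.\]
The lattice $U^*:=\Hom_G(L,\Lambda)$ inherits a polarizable Hodge structure, and $U^*\otimes\ZZ_2\cong U\otimes\ZZ_2$ because $\End_G(L)=\ZZ$. Thus $U^*$ defines an abelian surface $A_0^*$ with an identification $A_0^*[2]=A_0[2]$. We use it to transport $\tau$ and $S$ to $A_0^*$ and $A^*:=L\otimes A_0^*$.

The evaluation map $\mathrm{ev}\colon L\otimes U^*\to\Lambda$ becomes an isomorphism over $\ZZ_2$, so it is injective with cokernel of odd order $d$. The homomorphism $d\cdot\mathrm{ev}^{-1}$ then defines a morphism $\tilde V\to A^*$. This morphism is equivariant for an affine action of $Q$ on $A^*$ with the standard linear part. Up to the choice of origin, such an action is determined by a class in
\[H^1(Q,A^*)=H^2(Q,L\otimes U^*)=H^2(Q,L\otimes U\otimes\ZZ_2)=H^1(Q,A).\]
Here $Q$ acts linearly on the coefficients, and we have used that it is a $2$-group.

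The class in question is the image of the extension class of $\pi_1(V)$. By~\eqref{eq:H1} it is $d$ times the class of the action of $Q$ on $A$. The latter is represented by the homomorphism $Q\to S$ and is killed by $2$. As $d$ is odd, the two classes agree. So for a suitable origin, $G$ acts linearly on $A^*$ and $H$ acts by $x\mapsto\pm x+s$.

Altogether, we have a $Q$-equivariant morphism
\[\tilde V\to A^*\times D^*\times\tilde C_1^*\times C_2^*\times\dots\times C_m^*.\]
It descends to a morphism $f\colon V\to Y^*$ with $Y^*$ admissible and projective. Condition (i) holds by construction. Condition (ii) holds because the first cohomology groups of the curves form a direct sum in $H^1(\tilde V)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Since $\pi_1(X)=\pi_1(Y)$, Proposition~\ref{prop:group} gives a morphism $f\colon V\to Y^*$. The manifolds $Y^*$ and $Y$ have the same Betti numbers, so condition (iii) of Proposition~\ref{prop:small} follows from $b_j(V)\le b_j(X)$ and~\eqref{eq:excess}. That proposition yields
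\[b_4(V)\le b_4(Y)+2=b_4(X)-6.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A projective manifold with the Betti numbers of $X$ has dimension $n$. By Theorem~\ref{thm:sharp}, its fundamental group is not isomorphic to $\pi_1(X)$.
\end{proof}

\begin{rem}
The invariants in Theorem~\ref{thm:sharp} are defined for smooth projective varieties over any algebraically closed field of characteristic $0$. By the Lefschetz principle, no such variety has both the Betti numbers and the pro-$2$ fundamental group of $X$.
\end{rem}

\begin{thebibliography}{ABCKT96}

\bibitem[ABCKT96]{ABCKT96}
J.~Amor\'os, M.~Burger, K.~Corlette, D.~Kotschick, and D.~Toledo, \emph{Fundamental groups of compact K\"ahler manifolds}, Math. Surveys Monogr., vol.~44, Amer. Math. Soc., 1996.

\bibitem[AO02]{AO02}
M.~Andreatta and G.~Occhetta, \emph{Special rays in the Mori cone of a projective variety}, Nagoya Math. J. \textbf{168} (2002), 127--137.

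\bibitem[BBD82]{BBD82}
A.~Beilinson, J.~Bernstein, and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[Cat91]{Cat91}
F.~Catanese, \emph{Moduli and classification of irregular Kaehler manifolds (and algebraic varieties) with Albanese general type fibrations}, Invent. Math. \textbf{104} (1991), 263--289.

\bibitem[DJL17]{DJL17}
O.~Debarre, Z.~Jiang, and M.~Lahoz, \emph{Rational cohomology tori}, with an appendix by W.~F. Sawin, Geom. Topol. \textbf{21} (2017), 1095--1130.

\bibitem[FK00]{FK00}
J.~Franecki and M.~Kapranov, \emph{The Gauss map and a noncompact Riemann--Roch formula for constructible sheaves on semiabelian varieties}, Duke Math. J. \textbf{104} (2000), 171--180.

\bibitem[HW26]{HW26}
C.~Hacon and P.~Wang, \emph{Algebraic approximation of minimal models of K\"ahler varieties}, preprint, arXiv:2612.29544.

\bibitem[JL26]{JL26}
T.~Jiang and J.~Li, \emph{Projective realizations of K\"ahler groups}, preprint, arXiv:2611.39577.

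\bibitem[Kaw81]{Kaw81}
Y.~Kawamata, \emph{Characterization of abelian varieties}, Compositio Math. \textbf{43} (1981), 253--276.

\bibitem[KM98]{KM98}
J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Math., vol.~134, Cambridge Univ. Press, 1998.

\bibitem[Kod63]{Kod63}
K.~Kodaira, \emph{On compact analytic surfaces. III}, Ann. of Math. (2) \textbf{78} (1963), 1--40.

\bibitem[KS13]{KS13}
D.~Kotschick and S.~Schreieder, \emph{The Hodge ring of K\"ahler manifolds}, Compos. Math. \textbf{149} (2013), 637--657.

\bibitem[KW15]{KW15}
T.~Kr\"amer and R.~Weissauer, \emph{Vanishing theorems for constructible sheaves on abelian varieties}, J. Algebraic Geom. \textbf{24} (2015), 531--568.

\bibitem[Lin]{Lin}
H.-Y. Lin, \emph{Algebraic approximations of compact K\"ahler threefolds}, arXiv:1710.01083.

\bibitem[PaS19]{PS19}
M.~Paulsen and S.~Schreieder, \emph{The construction problem for Hodge numbers modulo an integer}, Algebra Number Theory \textbf{13} (2019), 2427--2434.

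\bibitem[PoS14]{PS14}
M.~Popa and C.~Schnell, \emph{Kodaira dimension and zeros of holomorphic one-forms}, Ann. of Math. (2) \textbf{179} (2014), 1109--1120.

\bibitem[Schn15]{Schnell15}
C.~Schnell, \emph{Holonomic D-modules on abelian varieties}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{121} (2015), 1--55.

\bibitem[Schr12]{Schrack12}
F.~Schrack, \emph{Algebraic approximation of K\"ahler threefolds}, Math. Nachr. \textbf{285} (2012), 1486--1499.

\bibitem[Voi04]{Voi04}
C.~Voisin, \emph{On the homotopy types of compact K\"ahler and complex projective manifolds}, Invent. Math. \textbf{157} (2004), 329--343.

\bibitem[Voi06]{Voi06}
C.~Voisin, \emph{On the homotopy types of K\"ahler manifolds and the birational Kodaira problem}, J. Differential Geom. \textbf{72} (2006), 43--71.

\bibitem[Wan16]{Wan16}
B.~Wang, \emph{Torsion points on the cohomology jump loci of compact K\"ahler manifolds}, Math. Res. Lett. \textbf{23} (2016), 545--563.

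\bibitem[Wi\'s91]{Wis91}
J.~A. Wi\'sniewski, \emph{On contractions of extremal rays of Fano manifolds}, J. Reine Angew. Math. \textbf{417} (1991), 141--157.

\end{thebibliography}
\end{document}
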